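\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\cpx}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{alg}[theorem]{Algorithm}
\numberwithin{equation}{section}

\begin{document}

\title[Decompositions of Generic Rank]
{Symmetric Tensor Decompositions of Generic Rank in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies the computation of rank decompositions for symmetric tensors
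of generic rank. For every sufficiently large fixed order, we give a randomized
polynomial-time algorithm that decomposes a Gaussian tensor, or any tensor
perturbed by exponentially small Gaussian noise. The number of terms is exactly
the Alexander--Hirschowitz number, even in the perfect cases, where there is no
spare parameter. The algorithm starts from a decomposition of zero, approximates
the input by switching small clusters of points between two positions, and
finishes with Newton's method. The required order is an absolute constant, but a
very large one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bS=\mathtt{S}^m(\cpx^{n+1})$ be the space of complex symmetric tensors of
order $m$. A {\it symmetric tensor decomposition} (STD) of $\mF\in\bS$ is an
equation
\begin{equation}\label{std}
\mF=(u_1)^{\otimes m}+\cdots+(u_r)^{\otimes m}.
\end{equation}
It is a {\it rank decomposition} if $r$ is as small as possible. For $m>4$,
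Alexander and Hirschowitz \cite{AH} proved that a general tensor has rank
\begin{equation}\label{rank}
r=\Big\lceil \frac{N}{n+1}\Big\rceil,\qquad N:=\dim\bS=\binom{n+m}{m}.
\end{equation}
From now on, $r$ denotes this number. The case is {\it perfect} if $n+1$ divides
$N$, which happens for instance when $n+1$ is prime to $m$. Then \eqref{std} has
as many equations as unknowns. This paper asks whether the decomposition promised
by \eqref{rank} can be found efficiently.

\subsection{Existing work on STD}

The catalecticant method \cite{IK}, Koszul flattenings \cite{OO,KMW} and the
linear cases of moment matrix extension \cite{BCMT,SLK} run in polynomial time.
For fixed $m$, they apply to ranks $O(n^{m/2})$, whereas the generic rank is about
$n^{m-1}/m!$. For sums of random sign vectors, the sum-of-squares algorithm of
\cite{Beyond} passes the threshold $n^{m/2}$ at the price of superpolynomial time.
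All these methods are designed to recover a short decomposition, usually a unique
one. At the generic rank, uniqueness almost never holds \cite{GM}, and the task is
to find one decomposition among many.

Nie \cite{Nie} proposed generating polynomials for this task. They reduce
\eqref{std} to a system of quadratic equations. He solves it either by Gr\"obner
bases, which limits the size, or by local numerical methods, which carry no
guarantee. Homotopy methods \cite{HOOS,BDHM} work well in practice, but have no
polynomial bound on their running time. Special algorithms exist for a few small
formats \cite{OO,LMR}. The solutions of Smale's 17th problem \cite{BP,Lai} do not
apply. They need all coefficients of the system to be random, and in \eqref{std}
only $\mF$ is. We know of no earlier polynomial-time guarantee at the generic
rank, for any fixed $m\geq3$ and growing $n$.

\subsection{Contributions}

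Let $\|\cdot\|$ be the standard Euclidean norm on tensors, and let $\mathcal G$ be
a standard complex Gaussian vector of $\bS$. We use the real number model, with
unit cost for arithmetic, comparisons, roots and Gaussian samples.

\begin{theorem}\label{main}
There is an absolute constant $m_0$ such that, for every $m\geq m_0$, there is a
randomized algorithm with the following property. Let
\[
\mF=\mF_0+\sigma\mathcal G,\qquad \|\mF_0\|\leq1,\qquad 2^{-n}\leq\sigma\leq1,
\]
where $\mF_0\in\bS$ is arbitrary. Given $\mF$ and an integer $B\geq1$, the
algorithm runs in time polynomial in $n$ and $B$. With probability $1-o(1)$ as
$n\to\infty$, uniformly in $\mF_0$ and $\sigma$, it returns $r$ vectors that are
within $2^{-B}$ of the vectors $u_1,\ldots,u_r$ of an exact rank decomposition
\eqref{std} of $\mF$.
\end{theorem}

So rank decompositions of generic length have polynomial smoothed complexity, in
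the spirit of \cite{ST,BCMV}. The theorem has two limitations. The constant $m_0$
is enormous, so the algorithm is not practical and small orders remain open. Also,
the guarantee holds with high probability, and not on a Zariski open set.

Buczy\'nski and Micha{\l}ek \cite{BM} recently bounded the maximal rank of
three-way tensors by using a decomposition of zero with surjective Jacobian. We
also start from a decomposition of zero. With only $r$ terms, however, its
Jacobian is never surjective: the $GL_{n+1}$-orbit would give a kernel of dimension
$(n+1)^2>r(n+1)-N$. Some equations are thus out of reach of the linearization, and
some parameters are wasted. We overcome this as follows.

\begin{itemize}
\item We build decompositions of zero that waste very few parameters. They are made
of clusters of $15$ points, each with two states that have almost the same sum
(\S\ref{sc:blocks}).
\item The missing equations are solved to exponential accuracy by choosing the
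states, one scale after another (\S\ref{sc:alg}).
\item A few clusters are moved by a tiny random amount, which the Gaussian noise
hides from the previous step. This makes the wasted parameters effective again
(\S\ref{ssc:sites}).
\item Small triangles of points fill the remaining dimensions exactly
(\S\ref{ssc:tri}). Newton's method then converges.
\end{itemize}

Lemma~\ref{lm:rand} is a quantitative counterpart of the results on generic
translates of subspaces in \cite{Nen,BC}. The rounding uses the Gram--Schmidt walk
\cite{BDGL}. The net argument in \S\ref{ssc:sites} is in the style of \cite{RV},
and the triangles act like the absorbers of extremal combinatorics.

\section{Preliminaries}

\noindent{\bf Notation.} We fix the constants
\[
L=600,\quad J=10^5,\quad d=5J+1,\quad q=520,\quad \kappa=41/40.
\]
The letter $c$ stands for constants that depend only on these. The absolute constant
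$K$ is large compared with every $c$, the order $m$ is large compared with $K$, and
$n$ is large compared with $m$. Constants in $O(\cdot)$ may depend on $m$, and
$\poly$ means $n^{O(1)}$. An event holds {\it with overwhelming probability}
(w.o.p.) if, for every fixed $C$, it fails with probability at most $N^{-C}$ for
large $n$. Polynomially many such events hold together w.o.p. We put
\[
h=n^4,\qquad \zeta=2^{-3h},\qquad \eta=2^{-h/20}.
\]

\subsection{Tensors as functionals}

As in \cite{Nie}, a tensor $\mF$ is a linear functional
$p\mapsto\langle p,\mF\rangle$ on polynomials of degree $\leq m$ in
$x_1,\ldots,x_n$, and $(1,z)^{\otimes m}$ is evaluation at $z$. For a power series
$v(y_1,\ldots,y_n)$, define $\delta_z(v)\in\bS$ by
\[
\langle p,\delta_z(v)\rangle=\big(v(\partial)p\big)(z).
\]
Thus $\delta_z(e^{u\cdot y})=(1,z+u)^{\otimes m}$. Terms of degree $>m$ play no role
and are discarded. Polynomials carry the Euclidean norm of their coefficients. If
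$\|z\|=O(1)$, then $\|\delta_z(v)\|=O(\|v\|)$. Let $\mE$ be the space of polynomials
in $y$ of degree $\leq J$.

\subsection{Known results}

Besides the inequalities of Burkholder and Remez and the Newton--Kantorovich
theorem, we use three results.

{\it The Gram--Schmidt walk} \cite{BDGL}. Given vectors $v_a$ of norm $\leq R$ and
starting values $\theta_a\in[-1,1]$, it finds in polynomial time random signs $s_a$
such that $\omega=\sum(\theta_a-s_a)v_a$ is subgaussian with parameter
$\sqrt{40}R$. So $|f(\omega)|\leq nR\|f\|$ w.o.p., for each fixed real linear
functional $f$.

{\it The matrix Bernstein inequality} \cite{Tro}. Let $Y_j$ be independent positive
semidefinite $M\times M$ matrices with $\|Y_j\|\leq R$ and
$\|\sum\bE Y_j\|\leq A$. Then $\|\sum(Y_j-\bE Y_j)\|\leq A/4$ with probability at
least $1-2Me^{-A/(40R)}$.

{\it Rado's theorem} \cite{Rado}. One can choose linearly independent vectors, one
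from each of the subspaces $V_1,\ldots,V_\mu$, if and only if
$\dim\sum_{l\in I}V_l\geq|I|$ for all $I$.

\subsection{Random translates of subspaces}

In the next lemma, $\bS$ is a real Euclidean space of dimension $2N$ with inner
product $(\cdot,\cdot)$. It is an irreducible $U(n+1)$-module, and the symmetric
operators that commute with the group are scalars. Random unitary matrices always
have the Haar distribution.

\begin{lemma}\label{lm:rand}
Let $X_1,\ldots,X_s$ ($s\leq N$) be independent random unitary translates of fixed
real subspaces of dimensions $\leq w:=N^{1/100}$. Let $P_j$ be their orthogonal
projectors, and let $N^{-1/10}\leq\alpha\leq1$.
\begin{itemize}
\item[(i)] Let $0\preceq\Delta\preceq I$ have rank $\leq\rho$ and be independent of
a random unitary $g$. For a fixed unit vector $a$ and fixed $p$, the $L^p$-norm of
$(\Delta ga,ga)$ is $O(\rho/N)$. In particular, $(\Delta ga,ga)\leq n\rho/N$ w.o.p.
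\item[(ii)] If $\sum\dim X_j\leq2N(1-\alpha)$, then w.o.p.\ every $x\in X_j$
satisfies $\dist(x,\sum_{i\neq j}X_i)^2\geq\alpha\|x\|^2/2$, for all $j$.
\item[(iii)] If $\sum\dim X_j\geq2N(1+\alpha)$, then
$\sum P_j\succeq(\alpha^2/n)I$ w.o.p.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Schur's orthogonality relations, a matrix coefficient at two unit vectors
has mean square at most $1/D$, where $D$ is the least dimension of an irreducible
constituent. Each constituent of the $p$-th complex tensor power of $\bS$ is a Schur
module of degree $mp$, so its dimension is at least $\binom{n+1}{mp}$. Hence
$\bE(ga,a')^{2p}=O(N^{-p})$ for unit vectors $a,a'$. Now diagonalize $\Delta$ and
use Minkowski's inequality.

For the other parts, let $A$ be the sum of some of the $P_j$, and let
$G=\eps(A+\eps)^{-1}$. For $\eps=0$, this means the projector onto $\ker A$. By
invariance, $\bE G=\lambda I$ for a scalar $\lambda$. We claim that if $X_0$ is a
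translate independent of $A$, then w.o.p.
\begin{equation}\label{conc}
|(Gx,x)-\lambda|\leq N^{-2/5}\quad\mbox{for all unit vectors }x\in X_0 .
\end{equation}
Let $G_j$ be defined like $G$, but without $P_j$. Then $0\preceq G_j-G\preceq I$,
and the rank of $G_j-G$ is at most $w$. Take $a,a'$ in the translated orthonormal
basis of $X_0$, and expose the $X_j$ one by one. The $j$-th martingale difference of
$(Ga,a')$ equals that of $((G-G_j)a,a')$, so its $L^p$-norm is $O(w/N)$ by (i). By
Burkholder's inequality, $(Ga,a')-\lambda(a,a')$ has $L^p$-norm $O(wN^{-1/2})$.
Since $w^2N^{-1/2}=N^{-0.48}$ and $p$ is arbitrary, \eqref{conc} follows.

(ii) Apply \eqref{conc} with $\eps=0$, $X_0=X_j$ and $A=\sum_{i\ne j}P_i$. Here
$\lambda\geq\alpha$.

(iii) Set aside subspaces of total dimension $2N\alpha'$, with
$\alpha/4\leq\alpha'\leq\alpha/2$. Let $A'$ be the sum of their projectors, let $A$
be the sum of the others, and let $\eps=\alpha^2/n$. For $X_j$ occurring in $A$, let
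$S_j$ be the compression of $G_j$ to $X_j$. By the Woodbury identity,
\[
2N\geq\tr A(A+\eps)^{-1}=\sum_j\tr S_j(\eps+S_j)^{-1}.
\]
As $G_j\succeq G$, \eqref{conc} gives $S_j\succeq\lambda-N^{-2/5}$ w.o.p. The
dimensions of these $X_j$ add up to at least $2N(1+\alpha/2)$. This forces
$\lambda-N^{-2/5}\leq2\eps/\alpha$. By \eqref{conc} again, w.o.p.\ the matrices
$Y_j=G^{1/2}P_jG^{1/2}$ of the subspaces set aside have norm at most $3\alpha/n$.
Given $A$, they are independent and their means add up to $\alpha'G$. Truncate them
at this norm, which changes the means negligibly, and apply Bernstein's inequality.
We get $G^{1/2}A'G^{1/2}\succeq\alpha'(G-I/2)$ w.o.p. Since $G^{-1}=I+A/\eps$, this
says that $A'+\frac{\alpha'}{2\eps}A\succeq\frac{\alpha'}2I$. As
$\alpha'\geq2\eps$, we obtain $A+A'\succeq\eps I$.
\end{proof}

\begin{lemma}\label{lm:remez}
Let $P$ be a polynomial of degree $O(n)$ in the entries of $g,g'\in U(n+1)$ and in
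two numbers $\tau,\tau'$ of modulus one. For independent uniformly random arguments,
$|P|\geq2^{-h/4}\sup|P|$ w.o.p.
\end{lemma}

\begin{proof}
The group $U(n+1)$ is a product of $O(n^2)$ circle subgroups, each consisting of
plane rotations or of phase changes of one coordinate. Multiply $g,g'$ by such
products with uniform angles, which does not change their law. Given $g,g'$, we get a
trigonometric polynomial with the same supremum and of degree $O(n)$ in each of
$O(n^2)$ angles. By Remez's inequality, such a polynomial in one angle is at least
$N^{-O(Cn)}$ times its maximum, except with probability $N^{-C}$. Expose the angles
one by one, and apply this with the unexposed angles at maximizing values. The total
loss is $\exp(-O(Cn^3\log n))$.
\end{proof}

\section{Switches and decompositions of zero}\label{sc:blocks}

\subsection{Switches}

Let $\Lambda\subset\mE$ be spanned by the monomials
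\[
y_1^iy_2^j\ \ (i+j\leq8),\qquad y_1^iy_2^jy_l\ \ (i+j\leq4,\ 3\leq l\leq n).
\]
Its dimension is $15(n+1)$, the number of parameters in $15$ rank-1 terms.

\begin{lemma}\label{lm:switch}
There is a nonzero form $e(y_1,y_2)$ of degree $9$ with the following property. For
small $t>0$ and $s=\pm1$, there are holomorphic families
\[
\varphi_t^s(x)=\sum_{i=1}^{15}\lambda_i(x)e^{u_i(x)\cdot y}
\qquad(x\in\Lambda,\ \|x\|\leq t^{35/4}),
\]
with the $\lambda_i$ bounded away from $0$ and $\infty$, such that:
\begin{itemize}
\item[(i)] $D\varphi_t^s$ differs from the inclusion of $\Lambda$ by $O(t^{3/4})$,
and $D^2\varphi_t^s=O(t^{-8})$;
\item[(ii)] $\varphi_t^+(x)-\varphi_t^-(x)=2t^9e+O(t^{19/2})$;
\item[(iii)] for $j>8$, the part of degree $j$ of $D\varphi_t^s(0)$ is $O(t^{j-8})$.
\end{itemize}
\end{lemma}

\begin{proof}
A general ternary octic has exactly $16$ decompositions of length $15$ \cite{RS}. Fix
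two of them. They are two weighted sets $(\lambda_i^\pm,p_i^\pm)$ of $15$ points in
$\cpx^2$ with the same moments $\sum\lambda_ip_i^\beta$ for $|\beta|\leq8$. By
generality, the moment map has an invertible Jacobian at both sets, and the
$15\times15$ catalecticant matrix is invertible. So each set imposes independent
conditions on polynomials of degree $\leq4$. The polynomials of degree $\leq5$ that
vanish on such a set cut it out. They also form the kernel of the matrix of moments
of order $\beta+\beta'$, with $|\beta|\leq4$ and $|\beta'|\leq5$; they are its
generating polynomials \cite{Nie}. Hence the two sets differ in some moment of order
$9$. Let $2e$ be the part of degree $9$ of
$\sum\lambda_i^+e^{p_i^+\cdot y}-\sum\lambda_i^-e^{p_i^-\cdot y}$.

Write $u_i=(tp_i,\nu_i)$ with $\nu_i\in\cpx^{n-2}$. At $(\lambda^\pm,p^\pm,0)$, the
two sums $\sum\lambda_ie^{u_i\cdot y}$ have the same $\Lambda$-component $x^0$. We
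require this component to be $x^0+x$. If $\|x\|$ is at most a small multiple of
$t^8$, the coefficients of $y_1^iy_2^j$ determine $(\lambda,p)$ near
$(\lambda^s,p^s)$, by the inverse function theorem. The other coefficients give an
invertible linear system for $\nu$, and $\|\nu\|=O(\|x\|/t^4)$.

On this larger ball, $\varphi_t^s=x^0+x+R_1+R_2$, where $R_1$ collects the remaining
terms of degree $\leq1$ in $\nu$, and $R_2$ those of degree $\geq2$. The part of
degree $j$ of $R_1$ is $O(t^{\max(j,9)})$, and $R_2=O(\|x\|^2/t^8)$. Cauchy's
estimates give (i) and (iii). Part (ii) holds at $x=0$ with error $O(t^{10})$, and
extends to $\|x\|\leq t^{35/4}$ by (i).
\end{proof}

\subsection{A decomposition of zero with few relations}

Let $b=\lfloor m/2\rfloor+1$, and let $k$ be the least even integer
$\geq n^{1/100}$. Put $Z=(\mathbb Z/k)^b$ and $\epsilon_i=(-1)^i$. Split the first
$bk$ variables into $b$ groups of size $k$. For $a\in Z$, let $z_a\in\cpx^n$ be zero
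outside the groups, and equal in the $j$-th group to
\[
\epsilon_{a_j}\big(\mathbf e_{a_j}-k^{-1}(1,\ldots,1)\big),
\]
where $\mathbf e_i$ is a unit coordinate vector. Put $w_a=\prod_j\epsilon_{a_j}$, and
define
\[
\iota(v)=\sum_{a\in Z}w_a\,\delta_{z_a}(v_a).
\]
Let $\mathcal J$ be the span of the functions on $Z$ that depend on at most $d$
coordinates, and let $\mN=\mathcal J\otimes\mE\subset\mE^Z$. Note that
$\dim\mN\leq n^c$ and $2\dim\mE^Z\leq N^{1/100}$.

\begin{lemma}\label{lm:zero}
{\rm(i)} If the power series $v_a$ does not depend on $a$, then $\iota(v)=0$.

{\rm(ii)} For all $v\in\mE^Z$, we have $\dist(v,\mN)\leq n^c\|\iota(v)\|$.
\end{lemma}

\begin{proof}
(i) In one group, the weights $\epsilon_i$ annihilate all polynomials of degree
$\leq1$. A monomial of degree $\leq m<2b$ has degree $\leq1$ in some group.

(ii) On the $k$ points of one group, a function $f$ orthogonal to $\epsilon$ is
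interpolated by $\sum\epsilon_if(i)x_i$. The function $\epsilon$ is interpolated by
$(1-2/k)^{-1}\sum\epsilon_ix_i^2$. Taking tensor products gives a linear operator
$f\mapsto\hat f$ of norm $O(1)$, with $\hat f(z_a)=f(a)$ for all $f\in\cpx^Z$. For
$S\subseteq\{1,\ldots,b\}$, let $H_S$ be the tensor product of $\epsilon^\perp$ in
the coordinates in $S$ and of $\cpx\epsilon$ in the others. The $H_S$ are spanned by
real vectors and decompose $\cpx^Z$ orthogonally. Each $f\in H_S$ is $w$ times a
function of the coordinates in $S$, and $\deg\hat f\leq m+2-|S|$.

Let $\chi_i=(x_i^2-(1-1/k)^2)(x_i^2-k^{-2})$ if $x_i$ is in a group, and
$\chi_i=x_i$ otherwise. At every $z_a$ we have $\chi_i=0$ and $|\chi_i'|\geq1/k$. For
$|\beta|,|\beta'|\leq J$, define an operator on $\cpx^Z$ by
\[
(M_{\beta'\beta}f)(a)=\partial^{\beta'}(\chi^\beta\hat f)(z_a).
\]
It is zero unless $\beta'\geq\beta$ entrywise. It acts only on the coordinates of $a$
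whose groups occur in $\beta'$, and its norm is at most $n^c$. The operator
$M_{\beta\beta}$ is multiplication by a function of modulus $\geq k^{-J}$. So
$M=(M_{\beta'\beta})$ is block triangular, with chains of length at most $J$.
Therefore $\|M^{-1}\|\leq n^c$, and each block of $M^{-1}$ acts on at most $J$
coordinates.

Put $u=M^T(wv)$. If $f\in\bigoplus_{|S|\geq4J+2}H_S$, then $\chi^\beta\hat f$ has
degree $\leq m$ and norm $O(\|f\|)$, and
\[
\sum_af(a)u_\beta(a)=\langle\chi^\beta\hat f,\iota(v)\rangle .
\]
So $u$ is within $n^c\|\iota(v)\|$ of a vector $u'$ with all
$u'_\beta\in\bigoplus_{|S|\leq4J+1}H_S$. The vector $wM^{-T}u'$ lies in $\mN$, and
it is within $n^c\|\iota(v)\|$ of $v$.
\end{proof}

Choose $b'=\lfloor b/(2d+1)\rfloor$ disjoint batches of $2d+1$ coordinates of $Z$.
For $\nu=1,\ldots,L$, let the {\it class} $Z_\nu$ consist of those $a$ whose sum over
every batch is $\nu$. Each class has density $\gamma=k^{-b'}$. We call the points of
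the $L$ classes {\it frozen}, and the other points {\it active}. Any $2d$ coordinates
are uniformly distributed on $Z_\nu$. Hence
\begin{equation}\label{equi}
\sum_{a\in Z_\nu}\|v_a\|^2=\gamma\|v\|^2\qquad(v\in\mN).
\end{equation}
If $v\in\mE^Z$ vanishes at the frozen points, then \eqref{equi} and
Lemma~\ref{lm:zero} give
\begin{equation}\label{act}
\|v\|\leq\poly\cdot\|\iota(v)\|.
\end{equation}
Let $\mN^f$ be the restriction of $\mN$ to the frozen points. By \eqref{equi},
restriction is a multiple of an isometry. Also, $\mN$ is invariant under translations
of $Z$. So an orthonormal basis $v^{(i)}$ of $\mN^f$ satisfies, at every frozen $a$,
\begin{equation}\label{lev}
\sum_i\|v_a^{(i)}\|^2=\frac{\dim\mN}{L\gamma|Z|}\leq\vartheta:=N^{-1/500}.
\end{equation}
Here we used $\gamma|Z|\geq n^{m/210}$.

\section{Approximate decompositions}\label{sc:alg}

\subsection{The arrangement of the terms}

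Put $\alpha_0=1$ and $\alpha_i=\alpha_{i-1}^3n^{-K}$ for $i=1,\ldots,q$. Since $m$ is
large,
\begin{equation}\label{room}
\alpha_q\geq N^{-1/20},\qquad\gamma\leq\alpha_qn^{-K}.
\end{equation}
We divide the $r$ terms into {\it blocks} of $15|Z|$ terms, $\mu$ {\it triangles} of
three terms, and one, two or three {\it single} terms. We do this so that
$\alpha_qN\leq3\mu(n+1)\leq2\alpha_qN$.

The {\it rounds} are the integers $p$ with $h\leq p<\kappa^qh$. {\it Stage} $i$
consists of the rounds with $\kappa^{i-1}h\leq p<\kappa^ih$. For $2\leq i\leq q$,
assign $\lceil\alpha_{i-1}N/(15(n+1)|Z|)\rceil$ blocks to stage $i$. Assign all other
blocks to stage $1$. Within each stage, distribute the blocks evenly among its $O(n^4)$
rounds.

Each block $j$ has an independent random unitary $g_j$, and one {\it site} for each
$a\in Z$. We write $a$ also for the site. If the block belongs to round $p$, put
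\[
t_a=2^{-p/9},\qquad\Psi_a(v)=w_a\,g_j\delta_{z_a}(v),\qquad e_a=\Psi_a(e).
\]
Note that $\poly\cdot t_a^{1/2}\leq\eta$. A site has a {\it state}
$s_a\in\{-1,0,1\}$, a {\it coordinate} $x_a\in\Lambda$, and the {\it value}
$\Psi_a(\varphi_{t_a}^{s_a}(x_a))$. Here $\varphi^0=(\varphi^++\varphi^-)/2$ represents
an undecided site. The value of a decided site is a sum of $15$ rank-1 symmetric
tensors.

Let $W_j$ be the sum of the spaces $\Psi_a(\Lambda)$ over the active sites of block
$j$. Let $\mW_i$ be the sum of the $W_j$ in stages $\leq i$, and let $\Pi_i$ be the
projector onto $\mW_i^\perp$. By \eqref{act}, the complex dimensions of these $W_j$
add up to a number between $(1-4\alpha_i)N$ and $(1-\alpha_q)N$.

\begin{lemma}\label{lm:lin}
The following hold w.o.p.
\begin{itemize}
\item[(i)] If $v^j\in\mE^Z$ and $v^j_a\in\Lambda$ at all active points, then
$\max_j\|\iota(v^j)\|\leq\poly\cdot\|\sum_jg_j\iota(v^j)\|$. In particular, the map
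$(x_a)\mapsto\sum\Psi_a(x_a)$, over the active sites, has least singular value
$\geq1/\poly$.
\item[(ii)] $\|\Pi_ie_a\|^2\leq n^c\alpha_i$ for all stages $i$ and all sites $a$.
\item[(iii)] Let $p$ be a round of stage $i$. There are real linear functionals
$\theta_a$ of norm $\leq n^c/\alpha_{i-1}$, indexed by the active sites of round $p$,
such that $\rho-\sum\theta_a(\rho)e_a\in\mW_i$ for all $\rho\in\bS$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The subspaces involved have total complex dimension at most
$(1-\alpha_q+n^c\gamma)N\leq(1-\alpha_q/2)N$. Use Lemma~\ref{lm:rand}(ii) and
\eqref{act}.

(ii) Leave out the block containing $a$. This only enlarges $\Pi_i$, and makes it
independent of that block. By (i), its rank is $O(\alpha_iN)$ w.o.p. Use
Lemma~\ref{lm:rand}(i).

(iii) Let $\Theta$ be the space of real functions on $Z$ that vanish at the frozen
points and are orthogonal to $\mathcal J$. Its dimension is at least $|Z|/2$. For
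$x\in\Lambda^Z$ and $\theta\in\Theta$, the vector $\theta\otimes e$ is orthogonal to
$x$ and to $\mN$. By Lemma~\ref{lm:zero}(ii),
\begin{equation}\label{coef}
\|\theta\|\leq n^c\|\iota(x+\theta\otimes e)\|.
\end{equation}
For the blocks of round $p$, enlarge $W_j$ to the real subspace
$W_j+g_j\iota(\Theta\otimes e)$. There are at least $\alpha_{i-1}N/(n^6|Z|)$ such
blocks. The subspaces of stages $\leq i$ now have total real dimension at least
$2N(1+\alpha_{i-1}/n^7)$. By Lemma~\ref{lm:rand}(iii), least squares writes every
$\rho$ as a sum of vectors from these subspaces, each of norm at most
$n^8\|\rho\|/\alpha_{i-1}$. They depend linearly on $\rho$. Now use \eqref{coef}.
\end{proof}

\subsection{The algorithm}

\begin{alg}\label{alg}
A method for rank decompositions of generic length. It stops with failure if some
step is undefined.
\begin{itemize}
\item[Step 0:] Draw the $g_j$. For each frozen site, draw $\xi_a$ uniformly from the
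disc $|\xi|\leq\zeta$. For each triangle and each single term, draw a unitary $g$. For
each triangle, also draw $\tau$ from the unit circle. A single term is
$\zeta g(1,0,\ldots,0)^{\otimes m}$, and a triangle is
\[
\zeta g\big[(1,0,\ldots,0)^{\otimes m}+(1,\zeta,0,\ldots,0)^{\otimes m}
+(1,0,\zeta\tau,0,\ldots,0)^{\otimes m}\big].
\]
\item[Step 1:] Put all $x_a=0$, and $s_a=0$ at the active sites. Choose the signs of
the frozen sites by the Gram--Schmidt walk, with vectors $t_a^9\Pi_1e_a$ and starting
values $0$.
\item[Step 2:] Let $U$ be the sum of the triangles, the single terms, and the tensors
$\Psi_a\big((e^{\xi_ay_3}-1)\varphi_{t_a}^{s_a}(0)\big)$ for frozen $a$. Put
$\mF'=2^{-2h}\mF-U$.
\item[Step 3:] Let $\rho$ always denote $\mF'$ minus the sum of the current values of
all sites. To {\it correct at stage} $i$ means to solve
$\sum\Psi_a(x_a')=(I-\Pi_i)\rho$ over the active sites of stages $\leq i$, and to add
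$x_a'\in\Lambda$ to $x_a$.

First correct at stage $1$. Then go through the rounds $p$ in increasing order. Let $i$
be the stage of the next round, with $i=q$ if $p$ is the last one. Choose the signs of
the active sites of round $p$ by the walk, with vectors $\Pi_ie_a$ and starting values
$2^p\theta_a(\rho)$. Then correct at stage $i$.
\item[Step 4:] Multiply the series of each frozen site by $e^{\xi_ay_3}$, which
translates its $15$ points. Add the triangles and the single terms. We now have $r$
rank-1 terms with sum $2^{-2h}\mF-\rho$. Apply Newton's method to reach
$2^{-2h}\mF$, and rescale.
\end{itemize}
\end{alg}

In Step 4, the variables are the $x_a$ of all sites, and the entries of the vectors in
the triangles and single terms, before $g$ is applied. We hold $r(n+1)-N\leq n$ entries
of one single term fixed. The Jacobian is then square.

\begin{prop}\label{pr:approx}
Suppose $\|\mF'\|\leq\poly\cdot2^{-2h}$. Then w.o.p.\ Step 3 is defined and keeps
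$\|x_a\|\leq t_a^{35/4}/2$ at all sites. It ends with $\|\rho\|\leq\poly\cdot2^{-P}$,
where $P$ is the last round.
\end{prop}

\begin{proof}
Assume the conclusions of Lemma~\ref{lm:lin}. We show by induction that, at the start
of a round $p$ of stage $i$,
\begin{equation}\label{inv}
\|\rho\|\leq\poly\cdot2^{-p},\qquad|\theta_a(\rho)|\leq2^{-p}
\mbox{ for the active sites of round }p.
\end{equation}
The polynomial factor will not depend on $p$.

Suppose \eqref{inv} holds for $p$, and let $i$ be the stage of the next round. By
Lemma~\ref{lm:switch}(ii), choosing the signs changes $\rho$ by
$-2^{-p}\sum s_ae_a$, up to an error $O(2^{-p}\eta)$. By Lemma~\ref{lm:lin}(iii), the
new $\Pi_i\rho$ is $2^{-p}(\omega+O(\eta))$, where
\[
\omega=\sum(2^p\theta_a-s_a)\Pi_ie_a,\qquad\|\omega\|\leq\poly,
\]
and $\theta_a$ is evaluated at the old residual. The correction has size at most
$\poly\cdot2^{-p}$, by Lemma~\ref{lm:lin}(i). Its nonlinear error is $O(2^{-p}\eta)$,
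by Lemma~\ref{lm:switch}(i). So the round ends with $\rho=2^{-p}(\omega+O(\eta))$. Each
functional $\theta$ of the next round satisfies w.o.p.
\[
|\theta(\omega)|\leq n\cdot n^c\alpha_i^{1/2}\cdot n^c\alpha_{i-1}^{-1}\leq1/4,
\]
by Lemma~\ref{lm:lin}(ii),(iii) and the choice of $K$. This proves \eqref{inv} for
$p+1$.

If all states and coordinates are $0$, the values in each block add up to zero, by
Lemma~\ref{lm:zero}(i). So after Step 1 the residual is
$-\sum s_at_a^9e_a+O(2^{-h}\eta)$, with the sum over the frozen sites. The same
argument then proves \eqref{inv} for $p=h$.

It remains to check that the coordinates stay in their domains. A site of stage $i$
first moves just before that stage begins. So its total movement is at most
$\poly\cdot2^{-\kappa^{i-1}h}$. On the other hand,
$t_a^{35/4}\geq2^{-(35/36)\kappa^ih}$, and $35\kappa/36<1$.
\end{proof}

\section{Properties of the Jacobian}

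\subsection{Decoupling}\label{ssc:dec}

The choices in Step 3 depend on the target in a complicated way. The noise in $\mF$
allows us to treat them as independent of the perturbations.

Condition on all random choices in Steps 0 and 1. Then $\mF'$ is the Gaussian tensor
$2^{-2h}\mF$, shifted by a vector of norm $\|U\|\leq\poly\cdot2^{-3h}$. Its standard
deviation in each direction is at least $2^{-2h-n}$. So the shift changes its law by at
most $\poly\cdot2^{n-h}$ in total variation. Up to this error in probability, we may
work in the {\it decoupled model}, where $\mF'$ is a copy of $2^{-2h}\mF$ that is
independent of Steps 0 and 1.

Step 3 uses only $\mF'$, the $g_j$, the frozen signs and its own random choices. So
{\it in the decoupled model, its outcome is independent of the $\xi_a$, the triangles
and the single terms}. We work in this model in \S\ref{ssc:sites} and
\S\ref{ssc:tri}. The Jacobian is always taken at the starting point of Newton's method.

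\subsection{The columns of the sites}\label{ssc:sites}

\begin{prop}\label{pr:sites}
W.o.p.\ the columns of the Jacobian that belong to the sites form a matrix with least
singular value at least $\zeta^{3L+1}$.
\end{prop}

\begin{proof}
Condition on everything except the $\xi_a$, and assume the conclusions of
Lemma~\ref{lm:lin} and Proposition~\ref{pr:approx}. The columns of an active site differ
from $\Psi_a|_\Lambda$ by $O(t_a^{3/4})$. So the active columns have least singular
value $\geq1/\poly$. Let $\mW'$ be their span. The projector $\Pi'$ onto
$(\mW')^\perp$ is within $\poly\cdot2^{-h/12}$ of $\Pi_q$.

For $v=(v_a)$, with $v_a\in\mE$ at each frozen site, put
$\Phi v=\Pi'\sum\Psi_a(v_a)$. Let $\mN^*$ be the direct sum of one copy of $\mN^f$ for
each block. By Lemmas~\ref{lm:lin}(i) and \ref{lm:zero}(ii), there is $R=\poly$ such
that
\[
\dist(v,\mN^*)\leq R\|\Phi v\|+\eta\|v\|.
\]
Let $\mK_0$ be spanned by the right singular vectors of $\Phi$ with singular values
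$\leq1/(RN)$. Then $\dim\mK_0\leq N$, unit vectors of $\mK_0$ are within $2/N$ of
$\mN^*$, and
\begin{equation}\label{k0}
\dist(v,\mK_0)\leq RN\|\Phi v\|\quad\mbox{for all }v.
\end{equation}

\smallskip\noindent
{\it Claim A. Let $\mK\subseteq\mK_0$ have dimension $u\geq1$, and let $\nu\leq L$. Then
some unit vector $v\in\mK$ has $\|v_a\|\geq N^{-3}$ at no fewer than $u/(4L\vartheta)$
sites of class $\nu$.}

Take an orthonormal basis $v^{(i)}$ of $\mK$, with projections $\bar v^{(i)}$ to
$\mN^*$. Give the site $a$ the mass $\sum_i\|\bar v_a^{(i)}\|^2$. By \eqref{lev}, each
site has mass at most $\vartheta$. By \eqref{equi}, class $\nu$ has mass at least
$u(1-4N^{-2})/L$. Let $S$ be the set of its sites with
$\sum_i\|v_a^{(i)}\|^2\geq N^{-2}$. The other sites of the class have total mass at most
$10/N$. So $|S|\geq u/(2L\vartheta)$. For each $a\in S$, a random unit vector of $\mK$
has $\|v_a\|\geq N^{-3}$ with probability at least $1/2$. This proves the claim.

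\smallskip
Let $T_a(\xi)\subset\mE$ be the image of $e^{\xi y_3}D\varphi_{t_a}^{s_a}(0)$, truncated
at degree $J$.

\smallskip\noindent
{\it Claim B. For a fixed unit vector $v\in\mE$ and $\eps>0$, the probability that
$\dist(v,T_a(\xi_a))\leq\eps$ is $O(\eps/\zeta^2)$.}

Compute modulo terms of degree $>J$, so that $T_a(\xi)=e^{\xi y_3}T_a(0)$. The space
$T_a(0)$ is close to $\Lambda$, and multiplication by $y_3^2$ maps $\Lambda$
isometrically into $\Lambda^\perp$. So one of $v$ and $y_3^2v$ has distance $\geq1/4$
from $T_a(0)$. Let $f$ be a functional of norm one that vanishes on $T_a(0)$ and detects
this distance. The polynomial $\xi\mapsto f(e^{-\xi y_3}v)$ has degree $\leq J$ and
coefficients of modulus $\leq1$. Its constant or its quadratic coefficient has modulus
$\geq1/8$. Such polynomials form a compact set, and none has a triple root at $0$. Hence
each has at most two roots in a fixed disc about $0$. On a smaller disc, its modulus is
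at least a constant times the product of the distances to those roots. The event in
question therefore puts $\xi_a$ within $O(\sqrt\eps)$ of one of two points. This proves
the claim.

\smallskip
Now put $\eps=\zeta^3$, and expose the classes one at a time. Let $R_\nu v$ be the tuple
of the components of $v_a$ orthogonal to $T_a(\xi_a)$, over the sites of class $\nu$.
Let $\mK_\nu$ be spanned by the right singular vectors of $R_\nu|_{\mK_{\nu-1}}$ with
singular values $\leq\eps$.

Condition on the earlier classes, and suppose $u=\dim\mK_{\nu-1}\geq1$. The unit sphere
of $\mK_{\nu-1}$ has an $\eps$-net with at most $(3/\eps)^{2u}$ points. Consider a net
point $v$ with $\|v_a\|\geq N^{-3}/2$ at $10u$ sites of class $\nu$. By Claim B, it
satisfies $\|R_\nu v\|\leq2\eps$ with probability at most $(\poly\cdot\zeta)^{10u}$. So,
except with probability $\zeta$, no unit vector of $\mK_\nu$ has $\|v_a\|\geq N^{-3}$ at
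$10u$ sites of class $\nu$. By Claim A,
\[
\dim\mK_\nu\leq40L\vartheta\,\dim\mK_{\nu-1}.
\]
Since $(40L\vartheta)^LN<1$, we get $\mK_L=0$ w.o.p.

Let $v\in\bigoplus T_a(\xi_a)$, so that all $R_\nu v=0$. If $v'$ is the nearest point of
$\mK_{\nu-1}$, then $\dist(v',\mK_\nu)\leq\|R_\nu v'\|/\eps\leq\|v-v'\|/\eps$. Hence
$\dist(v,\mK_\nu)\leq(2/\eps)\dist(v,\mK_{\nu-1})$. With \eqref{k0}, this gives
\[
\|v\|\leq\poly\cdot\zeta^{-3L}\|\Phi v\|.
\]
The truncated map $e^{\xi_ay_3}D\varphi_{t_a}^{s_a}(0)$ has least singular value
$\geq1/2$. By Lemma~\ref{lm:switch}(iii), the truncation error is $O(2^{-(J-7)h/9})$,
which is far smaller than $\zeta^{3L+1}$. So the frozen columns, projected by $\Pi'$,
have least singular value $\geq\zeta^{3L}/\poly$. Combine this with the bound for the
active columns.
\end{proof}

\subsection{The columns of the triangles}\label{ssc:tri}

Write $[x^\beta]$ for the tensor that extracts the coefficient of $x^\beta$. Let
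$\Delta$ be the space with basis
\[
[x_1^ix_2^j]\ (i+j\leq2),\quad[x_1^3],\quad[x_2^3],\quad
[x_l],\ [x_1x_l],\ [x_2x_l]\ (l\geq3).
\]
Its dimension is $3(n+1)-1$. Put $v'=[x_1^2x_2]$ and $v''=[x_1x_2^2]$.

The values and first derivatives at $(0,0),(1,0),(0,\tau)$ are nine independent
functionals on plane cubics. They span the annihilator of $x_1x_2(x_1+x_2/\tau-1)$. Now
shrink these points by the factor $\zeta$, and also take the derivatives in the
directions $l\geq3$. We see that, after right multiplication by a matrix of norm
$O(\zeta^{-4})$, the columns of a triangle are
\begin{equation}\label{limit}
g\cdot(\mbox{the basis of }\Delta,\ \ v'-\tau v'')+O(\zeta).
\end{equation}
For the $l$-th triangle, put $v_l'=g_lv'$, $v_l''=g_lv''$ and
$v_l=v_l'-\tau_lv_l''$. We call $v_l$ its {\it flexible vector}. The {\it fixed pieces}
are the spaces $g_l\Delta$ and the column spans of the single terms. Let $\mM$ be the
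span of the columns of all sites. When Proposition~\ref{pr:sites} holds, the dimensions
of $\mM$ and of the fixed pieces add up to $N-\mu$.

\begin{prop}\label{pr:tri}
W.o.p.\ the columns of the triangles and single terms, projected to $\mM^\perp$, have
least singular value at least $\zeta^5$.
\end{prop}

\begin{proof}
We first show that w.o.p.:
\begin{itemize}
\item[(a)] every unit vector of a fixed piece has distance $\geq1/\poly$ from the sum of
$\mM$ and the other fixed pieces;
\item[(b)] every functional $f$ that vanishes on $\mM$ and on the fixed pieces satisfies
$\|f\|\leq\poly\cdot\max_l\{|f(v_l')|,|f(v_l'')|\}$.
\end{itemize}
For (a), apply Lemma~\ref{lm:rand}(ii) to the $W_j$ and the fixed pieces, with
$\alpha=\mu/N$. A unit vector of a piece has squared distance $\geq\mu/(2N)$ from the sum
of all the other subspaces. Replacing $\mW_q$ by $\mW'$ changes this by $O(\eta)$. There
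are at most $L\gamma N$ frozen columns. Adding them lowers the projector onto the
complement by a projector of at most that rank, which is independent of the piece. By
Lemma~\ref{lm:rand}(i), applied to a basis of the piece, the squared distance drops by
$O(n^2\gamma)$. This is much less than $\mu/N$, by \eqref{room}.

For (b), add $v_l'$ and $v_l''$ to $g_l\Delta$. The total complex dimension becomes at
least $N+\mu-L\gamma N\geq N+\mu/2$, so Lemma~\ref{lm:rand}(iii) applies. Since $f$
vanishes on $\mW'$, its restrictions to the $W_j$ have norm $O(\eta\|f\|)$. This gives
(b).

Let $Q$ be the determinant whose columns are an orthonormal basis of $\mM$, the bases of
the fixed pieces, and $v_1,\ldots,v_\mu$. We next show that $Q\neq0$ w.o.p. Condition on
everything except the triangles, at an outcome for which (a) and (b) have positive
probability. The rank of an analytic family of matrices is almost everywhere constant. So
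almost surely the quotient of $\bS$ by $\mM$ and the fixed pieces has dimension $\mu$.
Also, the dimension of the image of $\sum_{l\in I}\operatorname{span}(v_l',v_l'')$ in
this quotient is almost surely a constant $\phi(I)$. The function $\phi$ is submodular,
and by symmetry it depends only on $|I|$. So it is concave in $|I|$. It equals $0$ for
$|I|=0$, and $\mu$ for $|I|=\mu$, by (b). Hence $\phi(I)\geq|I|$. By Rado's theorem and
multilinearity, $Q\neq0$ almost surely.

Let $f_l$ be the functional that equals $1$ on $v_l$ and vanishes on all other columns of
$Q$. We claim that w.o.p.
\begin{equation}\label{exch}
|f_l(v_i')|,\ |f_l(v_i'')|\leq2^h\qquad\mbox{for all }i,l.
\end{equation}
Fix $i\neq l$, and condition on everything except these two triangles. Let $[u,u']$ be
the determinant $Q$ with $u,u'$ in place of $v_i,v_l$. All suprema below are over
$(g_i,g_l,\tau_i,\tau_l)$. The four brackets that pair one of $v_i',v_i''$ with one of
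$v_l',v_l''$ are, up to sign, the Fourier coefficients of $Q=[v_i,v_l]$ in
$\tau_i,\tau_l$. So they are bounded by $\sup|Q|$. Put $P(g_i,g_l)=[v_i',v_i'']$. Then
$[v_l',v_l'']=\pm P(g_l,g_i)$, and the Pl\"ucker relation
\[
[v_i',v_i''][v_l',v_l'']=[v_i',v_l'][v_i'',v_l'']-[v_i',v_l''][v_i'',v_l']
\]
gives $|P(g_i,g_l)P(g_l,g_i)|\leq2\sup|Q|^2$ everywhere. The polynomials $P$ and $Q$ have
degree $O(n)$. By Lemma~\ref{lm:remez}, there is a point at which both factors on the left
are at least $2^{-h/4}\sup|P|$. So $\sup|P|\leq2^{h/4+1}\sup|Q|$. By the same lemma,
$|Q|\geq2^{-h/4}\sup|Q|$ w.o.p. By Cramer's rule, $f_l(u)=[v_i,u]/Q$. For $u=v_i'$ or
$v_i''$, the numerator has modulus $|P|$. For $u=v_l'$ or $v_l''$, it has modulus at most
$2\sup|Q|$. This proves \eqref{exch}.

By (b) and \eqref{exch}, $\|f_l\|\leq\poly\cdot2^h$. Consider a combination of the
flexible vectors and the bases of the fixed pieces, modulo $\mM$. The $f_l$ bound the
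coefficients of the flexible vectors, and then (a) bounds the others. So these columns,
projected to $\mM^\perp$, have least singular value $\geq2^{-h}/\poly$. The error
$O(\zeta)$ in \eqref{limit} is much smaller than this. Undoing the normalization costs a
factor $O(\zeta^{-4})$.
\end{proof}

\subsection{Convergence to a rank decomposition}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $\|\mF\|\leq N$ w.o.p. By \S\ref{ssc:dec}, the conclusions of
Propositions~\ref{pr:approx}, \ref{pr:sites} and \ref{pr:tri} hold in the original model
with probability $1-o(1)$. Assume that they do. The Jacobian has norm $\poly$ and is block
triangular with respect to $\mM\oplus\mM^\perp$. So its least singular value is at least
\[
\zeta^{3L+6}/\poly\geq2^{-6000h}.
\]
The last round satisfies $P\geq3\cdot10^5h$. Put $t=2^{-P/9}$, so that the residual is at
most $\poly\cdot t^9$. By Lemma~\ref{lm:switch} and Proposition~\ref{pr:approx}, the sum
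of the $r$ terms is holomorphic on the ball of radius $t^{35/4}/2$ about the starting
point. Its second derivative there is at most $\poly\cdot t^{-8}$. Moreover,
\[
\poly\cdot t^9\,2^{6000h}=o(t^{35/4}),\qquad
\poly\cdot t^9\,t^{-8}\,2^{12000h}=o(1).
\]
By the Newton--Kantorovich theorem, Newton's method converges quadratically to an exact
solution. Rescaling, and taking $m$-th roots of the weights, gives \eqref{std}. Since
$(r-1)(n+1)<N$, the tensors of rank less than $r$ lie in a proper subvariety. So this is
almost surely a rank decomposition.

There are $O(n^4)$ rounds, and each uses linear algebra and one Gram--Schmidt walk of
polynomial size. The two decompositions of the octic are fixed constants. Evaluating
$\varphi_t^s$ requires a linear solve and Newton's method for one nonsingular system of
$45$ equations. It is enough to do this to $n^5+B$ binary places, since all our estimates
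tolerate such errors. Step 4 needs $O(\log(n+B))$ iterations. So the running time is
polynomial in $n$ and $B$.
\end{proof}

\end{document}
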